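\documentclass[12pt,leqno]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[equation]{Example}

\newcommand{\para}[1]{\medskip\noindent{\bf #1}}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Oc}{\mathcal O}
\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\q}{\mathfrak q}
\newcommand{\uu}{\mathfrak u}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\inv}{inv}

\begin{document}

\title{Syzygies of pairs of matrices and\\ Bott's theorem for two-step flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
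\maketitle
\tableofcontents

\addtocounter{section}{-1}
\section{Introduction}

\para{A. Pairs of matrices.}
Let $E,V,G$ be complex vector spaces of dimensions $e,n,g$, and let $S$ be the ring of polynomial functions on the space of pairs
\[
E\xrightarrow{\ \phi\ }V\xrightarrow{\ \psi\ }G .
\]
Writing $I_k$ for the ideal of $k\times k$ minors, put
\[
A(a,b,c)=S/\bigl(I_{a+1}(\phi)+I_{b+1}(\psi)+I_{c+1}(\psi\phi)\bigr),\qquad A(a,b)=A(a,b,0).
\]
Two families of these rings are classical.
\begin{enumerate}
\item[(1)] If $c\le a\le e$, $c\le b\le g$ and $a+b-c\le n$, then $A(a,b,c)$ is the coordinate ring of an orbit closure of $GL(E)\times GL(V)\times GL(G)$, and every orbit closure arises in this way. These varieties are normal, with rational singularities \cite{ADK,LM}.
\item[(2)] If $a+b>n$, then $A(a,b)$ is the coordinate ring of a {\em variety of complexes} \cite{Ke,DS,Tc} which is in general reducible. The main example is $A(n,n)=S/I_1(\psi\phi)$, the nullcone of $GL(V)$ acting on vectors and covectors.
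\end{enumerate}
For a single matrix the minimal free resolution was found by Lascoux \cite{La}. In this paper we find all the terms of the minimal free resolutions in both families, as representations, with no restriction on $e,n,g$.

\para{B. Orbit closures and Bott's theorem.}
The first family is a case of the open problem of finding the Betti numbers of Kazhdan--Lusztig varieties \cite[Problem 6.12]{WY}. L\H{o}rincz \cite{Lo} showed that this case is equivalent to computing the cohomology of the bundles
\[
\Ec_{\lambda\mu}=\Sigma^\lambda(V/R')^*\otimes\Sigma^\mu R''
\]
on varieties of two-step flags $R'\subset R''\subset V$. Here $\Sigma^\lambda$ is the Schur functor. If $R'=R''$, the bundle is irreducible and Bott's theorem applies; compare \cite{PW}. Otherwise both factors involve $R''/R'$, the bundle need not be semisimple, and Bott's theorem gives only the first page of a spectral sequence. Several techniques for determining the cohomology are developed in \cite{Lo}. To our knowledge, no formula valid for all $\lambda,\mu$ was known.

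Our main result, Theorem \ref{thm:bott}, is such a formula. It expresses each cohomology group through cup diagrams, that is, through Kazhdan--Lusztig combinatorics of Grassmannians. The resolutions of all the orbit closures follow (Corollary \ref{cor:orbits}).

\para{C. The reducible case.}
Ideals of the form $I_1(\psi\phi)$ go back to Herzog \cite{He}. When one of the matrices is a vector, they and their relatives have been resolved in several cases, see \cite{BKM,SST} and the references there. For arbitrary sizes the Koszul homology of the generators was computed in \cite{SSW}, but we know of no earlier determination of the syzygies. A reducible variety is not an orbit closure, so the reduction of \cite{Lo} does not apply to it. Theorem \ref{thm:reducible} gives the syzygies by a rule with no cancellations. We deduce the regularity and the projective dimension of $S/I_1(\psi\phi)$ (Corollary \ref{cor:reg}).

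\para{D. Plan and method.}
Chapter 1 introduces the notation and states the main theorem.

Chapter 2 treats the reducible case and is independent of the main theorem. Two adjacent components are resolved by two Grassmannians of $V$. We interpolate between them by one Grassmannian of $V\oplus\CC$, and show that the syzygies of the union form the weight zero part of its cohomology. The underlying $\CC^*$-action is familiar from the variation of quotients \cite{Th}.

Chapter 3 recalls what we need about highest weight modules, and Chapter 4 proves the main theorem. We replace the inclusion $R'\subset R''$ by the condition $z(R')\subset R''$ for a variable matrix $z$. The cohomology of the resulting family is a module over $\mathfrak{gl}(2n)$, obtained by cohomological induction \cite{KnV}. The group we want is its fiber at $z=1$, an isotropy representation in the sense of \cite{V}. The action of $\mathfrak{gl}(2n)$ decides all the cancellations: each simple module either occurs at most once in the relevant spectral sequence, or is excluded by a translation functor.

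\para{E. What is not covered.}
We determine the terms of the resolutions and do not write down their differentials. Characteristic zero is used throughout. We make no claim about three or more composable matrices.

\numberwithin{equation}{subsection}

\section{The setting and the main theorem}

\subsection{Syzygies as cohomology}

We write $\lambda'$, $|\lambda|$ and $\ell(\lambda)$ for the transpose, size and length of a partition $\lambda$. The functor $\Sigma^\lambda$ is zero on bundles of rank less than $\ell(\lambda)$. A representation $N$ placed in degree $d$ is denoted $N[-d]$.

We have $S=\Sym(W)$ with $W=(E\otimes V^*)\oplus(V\otimes G^*)$. For $0\le a,b\le n$ the ring $A(a,b)$ is reduced \cite{DS,Tc}, and
\begin{equation}\label{eq:ring}
A(a,b)=\bigoplus_{\substack{\ell(\alpha)\le a,\ \ell(\beta)\le b\\ \ell(\alpha)+\ell(\beta)\le n}}
\Sigma^\alpha E\otimes\Sigma^{(\beta_1,\beta_2,\dots,0,\dots,-\alpha_2,-\alpha_1)}V\otimes\Sigma^\beta G^* .
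\end{equation}
For $a=b=n$ this is the decomposition of harmonic polynomials \cite{KaV}. The general case follows, since $I_{a+1}(\phi)$ is the sum of the $GL(E)$-isotypic components with $\ell(\alpha)>a$, and similarly for $\psi$.

Define graded $GL(V)$-modules $T^\bullet_{a,b}=T^\bullet_{a,b}(\lambda,\mu)$ by
\begin{equation}\label{eq:T}
\Tor_i^S(A(a,b),\CC)=\bigoplus_{\lambda_1\le e,\ \mu_1\le g}
\Sigma^{\lambda'}E\otimes T_{a,b}^{|\lambda|+|\mu|-i}(\lambda,\mu)\otimes\Sigma^{\mu'}G^* .
\end{equation}
The summand indexed by the partitions $\lambda,\mu$ has internal degree $|\lambda|+|\mu|$.

For $a+b\le n$, let $\Fl(a,n-b)$ be the variety of flags $R'\subset R''\subset V$ with $\dim R'=a$ and $\dim R''=n-b$. The next lemma is an instance of the Kempf--Lascoux--Weyman technique \cite[Ch.~5]{W}.

\begin{lem}\label{lem:KLW}
For $a+b\le n$ we have $T^\bullet_{a,b}(\lambda,\mu)=H^\bullet(\Fl(a,n-b),\Ec_{\lambda\mu})$. If $a+b=n$, the surjections of $A(a,b)$ onto $A(a-1,b)$ and $A(a,b-1)$ induce pullback of cohomology, followed by the natural inclusion of bundles.
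\end{lem}

\begin{proof}
Let $\xi=\bigl(E\otimes(V/R')^*\bigr)\oplus(R''\otimes G^*)$ and $\zeta=(W\otimes\Oc)/\xi$. By the Cauchy formula and the Borel--Weil--Bott theorem, $\Sym\zeta$ has no higher cohomology, and its space of sections has the decomposition \eqref{eq:ring}. The total space of $\zeta^*$ maps onto the reduced variety $\operatorname{Spec}A(a,b)$. Hence $A(a,b)\to H^0(\Sym\zeta)$ is injective, and therefore bijective. Thus
\[
0\to\Lambda^d\xi\to\Lambda^dW\otimes\Oc\to\Lambda^{d-1}W\otimes\zeta\to\dots\to\Sym^d\zeta\to0
\]
is an acyclic resolution of $\Lambda^d\xi$ whose global sections form the degree $d$ part of the Koszul complex of $A(a,b)$. This resolution is functorial in $\xi$. It remains to use $\Lambda^\bullet\xi=\bigoplus\Sigma^{\lambda'}E\otimes\Ec_{\lambda\mu}\otimes\Sigma^{\mu'}G^*$.
\end{proof}

We will use the coordinates
\begin{equation}\label{eq:xy}
x_j=j-1-\lambda_j,\qquad y_i=\mu_i-i .
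\end{equation}
Let $\ell(\mu)\le r$ and $\ell(\lambda)\le m$. Call $(r,m)$ {\em regular} if the numbers $x_1,\dots,x_m,y_1,\dots,y_r$ are distinct. In that case list them as $z_1>\dots>z_{r+m}$ and put
\[
d(r,m)=\#\{(j,i): j\le m,\ i\le r,\ x_j<y_i\},\qquad \sigma(r,m)=(z_k+k-m)_{1\le k\le r+m}.
\]
Bott's theorem \cite[\S4.1]{W} then reads as follows. On the Grassmannian $\Gr(r,U)$ of $r$-dimensional subspaces $R$ in a space $U$ of dimension $r+m$,
\begin{equation}\label{eq:bott}
H^\bullet\bigl(\Sigma^\lambda(U/R)^*\otimes\Sigma^\mu R\bigr)=
\begin{cases}\Sigma^{\sigma(r,m)}U\,[-d(r,m)]&\text{if $(r,m)$ is regular},\\0&\text{otherwise.}\end{cases}
\end{equation}

\subsection{Cup diagrams and the two-step Bott theorem}\label{sub:main}

Fix $a,b\ge0$ with $a+b\le n$.

\para{A. Diagrams.}
A {\em diagram} is a pair $\eta=(P|Q)$ of $n$-element subsets of $\ZZ$. We label an integer by $\vee$ if it lies only in $P$, by $\wedge$ if it lies only in $Q$, by $\times$ if it lies in both, and by $\circ$ otherwise. Read the labels from left to right, with $\vee$ as an opening bracket and $\wedge$ as a closing one. The matched pairs of brackets are the {\em cups} of the diagram. We write $\nu\subset\eta$ if $\eta$ is obtained from $\nu$ by choosing a set of cups of $\nu$, possibly empty, and interchanging the two labels on each.

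If $P=\{p_1>\dots>p_n\}$ and $Q=\{q_1<\dots<q_n\}$, put
\[
U_\eta=\Sigma^\gamma V\otimes\Sigma^\beta V^*,\qquad \gamma_i=p_i+i-b,\quad \beta_j=j-1-a-q_j .
\]
Define virtual representations $W_\nu$ of $GL(V)$ by the equations
\begin{equation}\label{eq:W}
U_\eta=\sum_{\nu\subset\eta}W_\nu .
\end{equation}
Interchanging the labels on a cup increases the sum of the elements of $P$ and does not move the labels $\times,\circ$. So \eqref{eq:W} splits into finite unitriangular systems. The entries of the inverse matrices are, up to sign, the values at $1$ of the Grassmannian Kazhdan--Lusztig polynomials, for which there is an explicit rule \cite{LS}, \cite[\S5]{BS2}. Together with the Littlewood--Richardson rule, this decomposes $W_\nu$ into irreducibles.

\para{B. Statement.}
Let $\lambda$ and $\mu$ be arbitrary dominant weights of $GL(n-a)$ and $GL(n-b)$. With the notation \eqref{eq:xy}, put
\[
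X=\{x_1,\dots,x_{n-a}\},\qquad Y=\{y_1,\dots,y_{n-b}\},\qquad J=\{-a,-a+1,\dots,b-1\}.
\]
For a $b$-element subset $I\subset J$ let $\bar I=J\setminus I$ and $\inv(I)=\#\{(i,k)\in I\times\bar I: i<k\}$. Call $I$ {\em admissible} if $I\cap Y=\bar I\cap X=\emptyset$. For such $I$ put
\[
\begin{gathered}
\eta_I=(Y\cup I\,|\,\bar I\cup X),\\
j(I)=\#\{(y,i)\in Y\times I:y>i\}+\#\{(x,k)\in X\times\bar I:x<k\}-\inv(I).
\end{gathered}
\]

\begin{thm}\label{thm:bott}
Each $W_\nu$ is an actual representation, possibly zero. For every $j$,
\[
H^j\bigl(\Fl(a,n-b),\Ec_{\lambda\mu}\bigr)\ \simeq\ \bigoplus_{\substack{I\ \mathrm{admissible}\\ j(I)=j}}\ \bigoplus_\nu\ W_\nu,
\]
where $\nu$ runs over the diagrams $\nu\subset\eta_I$ that have no cup with both ends in $J$.
\end{thm}

\begin{ex}
Let $a=b=1$, $n\ge4$ and $\lambda=\mu=(2,0,\dots,0)$. Both $\{0\}$ and $\{-1\}$ are admissible, with $j(I)=2$ and $j(I)=1$ respectively. Omitting the labels $\times,\circ$ and underlining those in $J$, we have
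\[
\eta_{\{0\}}=\vee\cdots\vee\,\underline{\wedge\vee}\,\wedge\cdots\wedge,\qquad
\eta_{\{-1\}}=\vee\cdots\vee\,\underline{\vee\wedge}\,\wedge\cdots\wedge .
\]
No other diagram $\nu$ satisfies $\nu\subset\eta_I$, and the second one has a cup inside $J$. So the only cohomology is
\[
H^2=W_{\eta_{\{0\}}}=\Lambda^2V\otimes\Lambda^2V^*-V\otimes V^*=\Sigma^{(1,1,0,\dots,0,-1,-1)}V .
\]
\end{ex}

\subsection{Resolutions of orbit closures}

Let $\kappa$ be a partition with $k$ boxes on its diagonal. Call it {\em $c$-wide} if $k=0$ or $\kappa_k\ge k+c$. In that case put
\[
\kappa[c]=(\kappa_1-c,\dots,\kappa_k-c,\underbrace{k,\dots,k}_{c},\kappa_{k+1},\kappa_{k+2},\dots).
\]

\begin{cor}\label{cor:orbits}
Let $c\le a\le e$, $c\le b\le g$ and $a+b-c\le n$. Then
\[
\Tor_i^S(A(a,b,c),\CC)=\bigoplus_{\lambda,\mu}\Sigma^{\lambda'[c]}E\otimes
H^{|\lambda|+|\mu|-i-ck}\bigl(\Fl(a-c,n-b),\Ec_{\lambda\mu}\bigr)\otimes\Sigma^{\mu'}G^* .
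\]
The sum is over partitions with $\lambda'$ $c$-wide, and $k$ is the number of diagonal boxes of $\lambda$. The summand has internal degree $|\lambda|+|\mu|$. The cohomology is given by Theorem \ref{thm:bott}, with $a-c$ in place of $a$.
\end{cor}

The reduction to two-step flags is due to L\H{o}rincz \cite{Lo}. We include the argument in the form we need.

\begin{proof}
Let $\Gamma=\Gr(e-c,E)\times\Fl(a-c,n-b)$, with tautological subbundle $E_1\subset E$. Consider the vector bundle on $\Gamma$ formed by the pairs with $\phi(E_1)\subset R'$ and $\psi(R'')=0$. It maps to the orbit closure. Over the open orbit this map is bijective, because there $E_1=\ker\psi\phi$, $R'=\phi(E_1)$ and $R''=\ker\psi$. So it is a resolution of a variety with rational singularities. By \cite[Theorems 5.1.2, 5.1.3]{W}, the degree $d$ part of $\Tor_i$ is $H^{d-i}(\Gamma,\Lambda^d\xi)$, where $\xi=\bigl(E_1\otimes(V/R')^*\bigr)\oplus(R''\otimes G^*)$. Now
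\[
\Lambda^\bullet\xi=\bigoplus\Sigma^{\lambda'}E_1\otimes\Ec_{\lambda\mu}\otimes\Sigma^{\mu'}G^* .
\]
By Bott's theorem, $H^\bullet(\Sigma^{\lambda'}E_1)$ is $\Sigma^{\lambda'[c]}E\,[-ck]$ if $\lambda'$ is $c$-wide, and is zero otherwise. Apply the K\"unneth formula.
\end{proof}

\section{Reducible varieties of complexes}

\subsection{Statement of the rule}

In this chapter $1\le a,b\le n$ and $a+b\ge n+1$. Fix partitions $\lambda,\mu$ with $\lambda_1\le e$ and $\mu_1\le g$, and put
\[
s=\#\{j:\lambda_j-j\ge\ell(\mu)\},\qquad t=\#\{i:\mu_i-i\ge\ell(\lambda)\}.
\]
For a regular pair $(r,m)$ with $\sigma=\sigma(r,m)$, define
\[
N(r,m)=\Sigma^\sigma V\quad\text{if }r+m=n,\qquad
N(r,m)=\bigoplus_\tau\Sigma^\tau V\quad\text{if }r+m=n+1 .
\]
The last sum is over all $\tau$ with $\sigma_1\ge\tau_1\ge\sigma_2\ge\dots\ge\tau_n\ge\sigma_{n+1}$ and $\sum\tau_k=\sum\sigma_k$. By the branching rule, it is the part of $\Sigma^\sigma(V\oplus\CC)$ fixed by the group $\CC^*$ which scales the second summand. Put
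\[
\begin{aligned}
\Omega_1&=\{(r,m)\text{ regular}: r+m=n+1,\ r\le a,\ m\le b\},\\
\Omega_0&=\{(r,m)\text{ regular}: r+m=n,\ r<a,\ m<b\}.
\end{aligned}
\]

\begin{thm}\label{thm:reducible}
The multiplicity space $T=T^\bullet_{a,b}(\lambda,\mu)$ in \eqref{eq:T} is as follows.
\begin{enumerate}
\item[(a)] If $s>0$ and $t>0$, then
\[
T=\bigoplus_{\Omega_1}N(r,m)[-d(r,m)]\ \oplus\ \bigoplus_{\Omega_0}N(r,m)[-d(r,m)-1].
\]
\item[(b)] If $s=0<t$, then $T$ is the sum of the $N(r,m)[-d(r,m)]$ over those $(r,m)\in\Omega_1$ for which $r=\ell(\mu)$ or $m=b$.
\item[(c)] If $t=0<s$, then $T$ is the same sum over those $(r,m)\in\Omega_1$ for which $m=\ell(\lambda)$ or $r=a$.
\item[(d)] If $s=t=0$, then $T=\CC[-|\lambda|]$ provided that $\mu=\lambda'$, $\ell(\mu)\le a$, $\ell(\lambda)\le b$ and $\ell(\lambda)+\ell(\mu)\le n+1$. Otherwise $T=0$.
\end{enumerate}
\end{thm}

\begin{ex}
Let $a=b=n$, $e=1$ and $g=n+1$. Case (d) contributes $\Sym^iE\otimes\Lambda^iG^*$ to $\Tor_i$ for $i\le n$. Case (b) contributes $\Sym^{i-1}E\otimes\Lambda^{n+2-i}V\otimes\Lambda^{n+1}G^*$ for $2\le i\le n+1$. There are no other terms, in agreement with the Betti numbers found in \cite[\S6]{SST}.
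\end{ex}

\subsection{Two adjacent components}

\begin{prop}\label{prop:adjacent}
Let $r+m=n+1$ with $r,m\ge1$.
\begin{enumerate}
\item[(a)] $T_{r,m}=N(r,m)[-d(r,m)]$ if $(r,m)$ is regular, and $T_{r,m}=0$ otherwise.
\item[(b)] If $\lambda_1<r$, then $T_{r,m}\to T_{r-1,m}$ is an isomorphism. If $\mu_1<m$, then $T_{r,m}\to T_{r,m-1}$ is an isomorphism.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{eq:ring}, the sequence
\[
0\to A(r,m)\to A(r,m-1)\oplus A(r-1,m)\to A(r-1,m-1)\to0
\]
is exact. It gives a long exact sequence
\begin{equation}\label{eq:LES}
\dots\to T^j_{r,m}\to T^j_{r,m-1}\oplus T^j_{r-1,m}\xrightarrow{\ \delta\ }T^j_{r-1,m-1}\to T^{j+1}_{r,m}\to\cdots
\end{equation}
By Lemma \ref{lem:KLW}, the map $\delta$ is the difference of the pullbacks from $\Gr(r,V)$ and $\Gr(r-1,V)$ to $\Fl(r-1,r)$.

(a) Let $\CC^*$ act on $\widetilde V=V\oplus\CC v$ trivially on $V$ and with weight $1$ on $v$. On $\Gr(r,\widetilde V)$, consider the bundle $\widetilde\Ec=\Sigma^\lambda(\widetilde V/R)^*\otimes\Sigma^\mu R$. This Grassmannian is covered by the open sets
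\[
U''=\{R: v\notin R\},\qquad U'=\{R: R\not\subset V\}.
\]
Let $R''$ denote the projection of $R$ to $V$, and let $R'=R\cap V$.

The map $R\mapsto R''$ identifies $U''$ with the total space of $\Hom(R'',\CC v)$ over $\Gr(r,V)$. Functions on the fibers have weights $\le0$, and only the constants have weight $0$. On $U''$ we have $R\simeq R''$, while $(\widetilde V/R)^*$ is an extension of a line of weight $-1$ by $(V/R'')^*$. So the weight zero part of the direct image of $\widetilde\Ec|_{U''}$ is $\Sigma^\lambda(V/R'')^*\otimes\Sigma^\mu R''$.

Similarly, $U'$ is the total space of $\Hom(\CC v,V/R')$ over $\Gr(r-1,V)$, and functions on the fibers have weights $\ge0$. Here $\widetilde V/R\simeq V/R'$, and $R$ is an extension of $\CC v$ by $R'$. The weight zero part of the direct image is $\Sigma^\lambda(V/R')^*\otimes\Sigma^\mu R'$.

Finally, $U'\cap U''$ is a principal $\CC^*$-bundle over $\Fl(r-1,r)$, and on it $\widetilde\Ec$ is the pullback of $\Ec_{\lambda\mu}$.

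All three projections are affine, and the restriction maps induce the natural inclusions of bundles. Hence the weight zero part of the Mayer--Vietoris sequence of $\widetilde\Ec$ is a long exact sequence of the form \eqref{eq:LES}, with the same map $\delta$, and with $H^j(\widetilde\Ec)^{\CC^*}$ in place of $T^j_{r,m}$. Since representations of $GL(V)$ are semisimple, these two spaces are isomorphic. Now apply \eqref{eq:bott}.

(b) The projection $\Fl(r-1,r)\to\Gr(r,V)$ has fibers $\mathbb P^{r-1}$, on which $R''/R'$ restricts to $\Oc(1)$. The bundle $\Sigma^\lambda(V/R')^*$ has a filtration with quotients
\[
\Sigma^{\lambda/(k)}(V/R'')^*\otimes(R''/R')^{-k},\qquad 0\le k\le\lambda_1,
\]
in which $k=0$ is the subbundle. If $\lambda_1<r$, the quotients with $k>0$ are acyclic on the fibers. So $T_{r,m-1}\to T_{r-1,m-1}$ is an isomorphism, and the first claim follows from \eqref{eq:LES}. The second follows in the same way from the projection to $\Gr(r-1,V)$, whose fibers are $\mathbb P^{m-1}$.
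\end{proof}

\subsection{Arbitrary rank conditions}

\begin{lem}\label{lem:degree}
We have $s=0$ if and only if $\lambda_1\le\ell(\mu)$. Moreover:
\begin{enumerate}
\item[(a)] If $(r,m)$ is regular and $r>\ell(\mu)$, then $(r-1,m)$ is regular and $d(r,m)=d(r-1,m)+s$.
\item[(b)] If $s=0$ and $(r,m)$ is regular, then so is $(r+1,m)$.
\item[(c)] If $s>0$ and $(r,m)$ is regular, then $r<\lambda_1$.
\end{enumerate}
The same statements hold with $(r,s,\lambda,\mu)$ and $(m,t,\mu,\lambda)$ interchanged.
\end{lem}

\begin{proof}
The number $s$ counts the $x_j$ which are less than $-\ell(\mu)$, and $y_i=-i$ for $i>\ell(\mu)$. This gives the first assertion and (b). If $(r,m)$ is regular, none of the $x_j$ lies in $[-r,-\ell(\mu)-1]$, so exactly $s$ of them are less than $-r$. This gives (a), and also (c), since $x_1=-\lambda_1$. The reflection $z\mapsto-1-z$ exchanges the roles of $x$ and $y$.
\end{proof}

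\begin{proof}[Proof of Theorem \ref{thm:reducible}]
Consider the sequence
\[
0\to A(a,b)\to\bigoplus_{\substack{r+m=n+1\\ r\le a,\ m\le b}}A(r,m)\to\bigoplus_{\substack{r+m=n\\ r<a,\ m<b}}A(r,m)\to0,
\]
where the component of the second map in $A(r,m)$ is the difference of the projections from $A(r+1,m)$ and $A(r,m+1)$. A summand $(\alpha,\beta)$ of $A(a,b)$ in \eqref{eq:ring} occurs in the middle term for $r$ in a nonempty interval, and in the last term once for each pair of consecutive values of $r$ in that interval. No other summands occur. So the sequence is exact.

By \eqref{eq:bott}, Lemma \ref{lem:KLW} and Proposition \ref{prop:adjacent}(a), the space $T$ is therefore the direct sum of the kernel and the shifted cokernel of a degree-preserving map
\[
\partial:\ \bigoplus_{\Omega_1}N(r,m)[-d(r,m)]\longrightarrow\bigoplus_{\Omega_0}N(r,m)[-d(r,m)].
\]
Its components go from $(r,m)$ to $(r-1,m)$ and to $(r,m-1)$. Suppose that $(r,m)\in\Omega_1$ and $(r-1,m)\in\Omega_0$. If $s>0$, the component between them is zero, because the degrees differ by $s$. If $s=0$, then $\lambda_1\le\ell(\mu)<r$, and the component is an isomorphism by Proposition \ref{prop:adjacent}(b). Likewise the component to $(r,m-1)$ is zero if $t>0$ and an isomorphism if $t=0$.

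In case (a) we get $\partial=0$.

In case (b), every $(r,m)\in\Omega_0$ cancels against $(r+1,m)$, which lies in $\Omega_1$ by Lemma \ref{lem:degree}(b). What remains are the $(r,m)\in\Omega_1$ with $(r-1,m)\notin\Omega_0$, that is, with $r=\ell(\mu)$ or $m=b$. Case (c) is symmetric.

In case (d), all the numbers $x_1,\dots,x_m,y_1,\dots,y_r$ lie in $[-r,m-1]$. They are distinct exactly when they fill this interval, that is, when $\mu=\lambda'$. Then $\sigma(r,m)=0$. Also $d(r,m)=|\lambda|$, since $x_j<y_i$ means that $(j,i)$ is a box of $\lambda$. The sets $\Omega_1$ and $\Omega_0$ are the vertices and edges of a path, and $\partial$ is its coboundary map, up to nonzero scalars. So $\partial$ is onto, and its kernel is one-dimensional if $\Omega_1\ne\emptyset$. This happens exactly under the stated inequalities.
\end{proof}

\subsection{Regularity and projective dimension}

If $e+g\le n+1$, the ideal $I_1(\psi\phi)$ is a complete intersection. The remaining cases are covered by the following statement, where $k_+=\max(k,0)$.

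\begin{cor}\label{cor:reg}
Let $e,n,g\ge1$ and $e+g\ge n+1$. Then $A=S/I_1(\psi\phi)$ satisfies
\[
\begin{aligned}
\operatorname{reg}A&=\max\{rm:\ r+m=n+1,\ 1\le r\le e,\ 1\le m\le g\},\\
\operatorname{pd}_SA&=eg-\min\{(e-n)_+(g-1),\ (e-1)(g-n)_+\}.
\end{aligned}
\]
\end{cor}

\begin{proof}
Take $a=b=n$, and let $\Xi$ be the set of pairs in the first formula. We show that a nonzero summand of $T^j_{n,n}(\lambda,\mu)$, with homological degree $i=|\lambda|+|\mu|-j$, satisfies
\begin{equation}\label{eq:bounds}
j\le rm,\qquad i\le em+gr-rm\qquad\text{for some }(r,m)\in\Xi .
\end{equation}
In case (d) we have $i=j=|\lambda|\le\ell(\mu)\ell(\lambda)$, and we take any $(r,m)\in\Xi$ with $r\ge\ell(\mu)$ and $m\ge\ell(\lambda)$.

In the other cases, a nonzero summand $N(r,m)$ has $r\le e$. If $s>0$, then even $r<e$, by Lemma \ref{lem:degree}(c). If $s=0<t$, then $r=\ell(\mu)$, since $m=n$ also forces this. Nonvanishing of $N(r,m)$ requires $\sigma_{n+1}\le0$, that is, $z_{n+1}\le-r$. As $y_r>-r$, we get $-\lambda_1=x_1\le-r$, so $r\le e$. Symmetrically $m\le g$, with strict inequality if $t>0$.

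It follows that $z_k\ge-e$ for all $k$. Counting the $z_k$ below $x_l$ gives $\#\{k\le r:y_k<x_l\}\le e-\lambda_l$. Summing over $l\le m$, we get $rm-d(r,m)\le em-|\lambda|$. Together with $|\mu|\le gr$ and $d(r,m)\le rm$, this proves \eqref{eq:bounds} for the summands indexed by $\Omega_1$. For $(r,m)\in\Omega_0$ in case (a), the same inequalities give \eqref{eq:bounds} for the pair $(r+1,m)\in\Xi$.

Conversely, let $(r,m)\in\Xi$, $\lambda=(e^m)$ and $\mu=(g^r)$. Then $x_m<y_r$, so $d(r,m)=rm$ and $\sigma(r,m)=((g-m)^r,(r-e)^m)$. Hence $N(r,m)\ne0$. It occurs in $T$, since $r=\ell(\mu)$ and $m=\ell(\lambda)$. So both bounds in \eqref{eq:bounds} are attained. Finally, $em+gr-rm=eg-(e-r)(g-m)$, and on $\Xi$ the product $(e-r)(g-m)$ is smallest at $r=\min(e,n)$ or at $m=\min(g,n)$.
\end{proof}

\section{Recollections on highest weight modules}

\subsection{Parabolic category $\Oc$}

\para{A. Notation.}
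Let $V_1,V_2$ be two copies of $V=\CC^n$. Put $\g=\mathfrak{gl}(V_1\oplus V_2)$ and $K=GL(V_1)\times GL(V_2)$. We have
\[
\g=\uu^-\oplus\kk\oplus\uu,\qquad \uu=\Hom(V_2,V_1),\quad\uu^-=\Hom(V_1,V_2).
\]
The trace form identifies $B=U(\uu^-)$ with $\CC[\uu]$.

The {\em positions} of a weight $w\in\ZZ^{2n}$ are the numbers $w_i-i+n$. Their multiset determines the central character. Let $P_1,\dots,P_k$ be subsets of $\ZZ$ of total size $2n$. We denote by $M(P_1|\cdots|P_k)$ the generalized Verma module, for the block upper triangular subalgebra with blocks of sizes $|P_1|,\dots,|P_k|$, whose highest weight has as positions the elements of $P_1$ in decreasing order, then those of $P_2$, and so on.

For a diagram $\eta=(P|Q)$ put $\Delta(\eta)=M(P|Q)$, and let $L(\eta)$ be its simple quotient. Let $\Oc_K$ be the category of $(\g,K)$-modules which are finitely generated over $B$. This is the integral parabolic category $\Oc$. Its objects have finite length, and its simple objects are the $L(\eta)$.

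The multiplicities in $\Oc_K$ go back to \cite{LS,ES}. We use them in the form given in \cite[Theorem 5.2]{BS1} and \cite[Theorem 1.1]{BS3}.

\begin{thm}\label{thm:mult}
The multiplicity $[\Delta(\eta):L(\nu)]$ is $1$ if $\nu\subset\eta$, and $0$ otherwise.
\end{thm}

\para{B. Translation functors.}
Let $u\in\ZZ$. The exact functor $\theta^+_u$ tensors a module with $\CC^{2n}$ and projects to the central character in which one position $u$ is replaced by $u+1$. The functor $\theta^-_u$ uses the dual of $\CC^{2n}$ and replaces one position $u+1$ by $u$. By the tensor identity, $\theta^+_uM(P_1|\cdots|P_k)$ has a filtration whose quotients are obtained by replacing $u$ with $u+1$ in one of the sets $P_i$ that contains $u$ but not $u+1$. The analogous statement holds for $\theta_u^-$; see \cite[Ch.~7, 9]{Hu}.

\begin{lem}\label{lem:transl}
Suppose that $\nu$ has the label $\vee$ at $u$.
\begin{enumerate}
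\item[(a)] If the label at $u+1$ is $\wedge$, then $\theta^+_uL(\nu)\ne0$.
\item[(b)] If the label at $u+1$ is $\times$, then $\theta^-_uL(\nu)\simeq L(\nu')$, where $\nu'$ is obtained by interchanging the labels at $u$ and $u+1$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) In the Grothendieck group, $[L(\nu)]$ is $[\Delta(\nu)]$ plus a combination of classes $[\Delta(P|Q)]$ for which the sum of $P$ is smaller than for $\nu$. The functor $\theta_u^+$ takes each of these Verma modules to a Verma module or to zero. The only diagram $\eta\neq\nu$ with $\theta^+_u\Delta(\eta)=\theta_u^+\Delta(\nu)$ is obtained by interchanging the labels at $u$ and $u+1$, and its sum is larger. So $[\theta^+_u\Delta(\nu)]$ has coefficient $1$ in $[\theta_u^+L(\nu)]$.

(b) We have $\theta^-_u\Delta(\eta)=\Delta(\eta')$ for all $\eta$ with the central character of $\nu$. The bijection $\eta\mapsto\eta'$ preserves the relation $\subset$. By Theorem \ref{thm:mult}, $[\theta^-_uL(\nu)]=[L(\nu')]$.
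\end{proof}

\subsection{Derived Bernstein functors}

\para{A. Definition.}
Fix $a,b$ as in \S\ref{sub:main}. Let $R''\subset V_1$ and $R'\subset V_2$ be spanned by the first $n-b$ and the first $a$ basis vectors. Let $Q_K\subset K$ be their stabilizer, with Lie algebra $\q_K$, block diagonal Levi subgroup $H$, and nilradical $\mathfrak n_K$. Thus
\[
K/Q_K=\Gr(n-b,V_1)\times\Gr(a,V_2),\qquad D:=\dim K/Q_K=b(n-b)+a(n-a).
\]
For a $(\g,H)$-module $M$, put
\[
\Pi_i(M)=H_i(\kk,H;\CC[K]\otimes M).
\]
The homology is taken with respect to right translations on $\CC[K]$ and the given action on $M$. The group $K$ acts by left translations, and $y\in\g$ acts on a function $f:K\to M$ by
\begin{equation}\label{eq:action}
(yf)(k)=(\operatorname{Ad}(k^{-1})y)\cdot f(k).
\end{equation}
This makes $\Pi_i(M)$ a $(\g,K)$-module \cite{DV,KnV}. The functors $\Pi_i$ have long exact sequences, preserve central characters, and commute with tensoring by finite-dimensional representations of $GL(2n)$. In particular,
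\begin{equation}\label{eq:commute}
\Pi_i(\theta^\pm_uM)\simeq\theta_u^\pm\Pi_i(M).
\end{equation}

\para{B. Generalized Verma modules.}
The following computation is standard. We recall it in order to keep track of the action of $B$.

\begin{lem}\label{lem:geom}
Let $\q\subset\g$ be a block upper triangular subalgebra with $\q\cap\kk=\q_K$, and let $M=U(\g)\otimes_\q F$ be a generalized Verma module with integral highest weight. Put $N=F\otimes\Sym(\uu^-/(\q\cap\uu^-))$ and $\mathcal N=K\times_{Q_K}N$. Then, as $K$-equivariant $B$-modules,
\[
\Pi_i(M)\simeq H^{D-i}(K/Q_K,\mathcal N\otimes\omega),
\]
where $\omega$ is the canonical bundle. In particular, $\Pi_i(M)\in\Oc_K$.
\end{lem}

\begin{proof}
We have $\uu\subset\q$, and $\q\cap\uu^-$ kills $F$: it is zero in all cases except when a block of $\q$ meets both $V_1$ and $V_2$, and in that case we assume, as will hold below, that this block acts trivially on $F$. By the Poincar\'e--Birkhoff--Witt theorem, $N$ is the $B$-submodule of $M$ generated by $F$, and $M=U(\kk)\otimes_{\q_K}N$. Shapiro's lemma and Poincar\'e duality for $\mathfrak n_K$ give
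\[
\Pi_i(M)\simeq H_i(\mathfrak n_K,\CC[K]\otimes N)_H\simeq H^{D-i}(\mathfrak n_K,\CC[K]\otimes N\otimes\Lambda^D\mathfrak n_K)^H .
\]
The last space is the stated sheaf cohomology. The first isomorphism is induced by the inclusion $N\subset M$, so both are compatible with \eqref{eq:action} for $y\in\uu^-$. Finally, $\mathcal N$ is a coherent sheaf on $(K/Q_K)\times\uu$, so its cohomology is finitely generated over $B$.
\end{proof}

Lemma \ref{lem:geom} is stated, and will be used, only under the assumption made in its proof: a block of $\q$ that meets both $V_1$ and $V_2$ acts trivially on $F$.

\begin{cor}\label{cor:four}
Let $|Y|=n-b$, $|I|=b$, $|\bar I|=a$ and $|X|=n-a$. Then $\Pi_i\,M(Y|I|\bar I|X)$ is zero unless $Y\cap I=\bar I\cap X=\emptyset$ and
\[
i=\#\{(y,l)\in Y\times I:y<l\}+\#\{(k,x)\in\bar I\times X:k<x\}.
\]
In that case it is $\Delta(Y\cup I\,|\,\bar I\cup X)$.
\end{cor}

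\begin{proof}
Here $\q\cap\uu^-=0$, so $\Pi_i=B\otimes H^{D-i}(K/Q_K,(K\times_{Q_K}F)\otimes\omega)$. By Serre duality and Bott's theorem, the second factor vanishes except in the stated case. There it is the irreducible $K$-module with positions $(Y\cup I\,|\,\bar I\cup X)$. It is killed by $\uu$, because the element of the center of $\kk$ that grades $\g$ has its largest eigenvalue on it. As it generates $\Pi_i$ freely over $B$, the module $\Pi_i$ is the stated Verma module.
\end{proof}

\section{Proof of the two-step Bott theorem}

\subsection{Outline of the proof}

\para{A. The module and the fiber functor.}
With $X,Y,J$ as in \S\ref{sub:main}, put
\[
M=M(Y|J|X).
\]
It is induced from the subalgebra $\q$ with blocks of sizes $n-b$, $a+b$, $n-a$. The middle block has highest weight $0$, so it acts trivially, and Lemma \ref{lem:geom} applies.

Let $\chi=(\det V_1)^{n-b}\otimes(\det V_2)^{a-n}$. For $N\in\Oc_K$, let $\Phi(N)$ be the fiber of the $B$-module $N\otimes\chi$ at the identity matrix $1\in\uu=\Hom(V_2,V_1)$. It is a representation of the stabilizer of $1$, which is the diagonal subgroup $GL(V)\subset K$. The $K$-orbit of $1$ is open, and equivariant coherent sheaves on an orbit are locally free. Hence $\Phi$ is exact.

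The module $\Delta(\eta)$ is free over $B$, and comparing highest weights gives $\Phi(\Delta(\eta))=U_\eta$. By Theorem \ref{thm:mult} and \eqref{eq:W},
\begin{equation}\label{eq:WL}
W_\nu=\Phi(L(\nu)).
\end{equation}
This proves the first assertion of Theorem \ref{thm:bott}.

\para{B. Three steps.}
The second assertion rests on the following propositions, proved in \S\ref{sub:end}. For a diagram $\nu$ put
\[
m_j(\nu)=[\Pi_{D-j}(M):L(\nu)],\qquad c_j(\nu)=\#\{I\text{ admissible}: j(I)=j,\ \nu\subset\eta_I\}.
\]

\begin{prop}\label{prop:fiber}
$\Phi(\Pi_{D-j}(M))\simeq H^j(\Fl(a,n-b),\Ec_{\lambda\mu})$.
\end{prop}

\begin{prop}\label{prop:bound}
We have $m_j(\nu)\le c_j(\nu)$ for all $j$, and $\sum_j(-1)^jm_j(\nu)=\sum_j(-1)^jc_j(\nu)$.
\end{prop}

\begin{prop}\label{prop:vanish}
If $\nu$ has a cup with both ends in $J$, then $m_j(\nu)=0$ for all $j$.
\end{prop}

\para{C. The theorem follows from the three steps.}
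Suppose that $\nu$ has no cup with both ends in $J$. All the diagrams $\eta_I$ have the same labels outside $J$, and every cup of $\nu$ has an end outside $J$. So if $\nu\subset\eta_I$, the set of cups on which the labels are interchanged does not depend on $I$. Thus there is at most one such $I$, that is, $\sum_jc_j(\nu)\le1$. Proposition \ref{prop:bound} now gives $m_j(\nu)=c_j(\nu)$ for all $j$.

For all other $\nu$ we have $m_j(\nu)=0$, by Proposition \ref{prop:vanish}. This determines the composition factors of $\Pi_{D-j}(M)$. Apply the exact functor $\Phi$, and use \eqref{eq:WL} and Proposition \ref{prop:fiber}. Since representations of $GL(V)$ are semisimple, we obtain Theorem \ref{thm:bott}.\qed

\subsection{End of the proof}\label{sub:end}

\para{A. Proof of Proposition \ref{prop:fiber}.}
We use Lemma \ref{lem:geom}, and let $R'',R'$ also denote the tautological subbundles on $K/Q_K$. We have $\q\cap\uu^-=\Hom(V_1/R'',R')$, and the annihilator of this space in $\uu$ is $\{z: z(R')\subset R''\}$. So $\mathcal N$ is the direct image of the pullback of $K\times_{Q_K}F$ to the vector bundle
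\[
Z=\{(z,R'',R')\in\uu\times K/Q_K:\ z(R')\subset R''\}.
\]
The highest weight of $M$ has entries $\mu_i-n$ in the first block, $0$ in the second, and $n-\lambda_j$, in reverse order, in the third. Therefore
\[
\begin{aligned}
K\times_{Q_K}F&=\Sigma^\mu R''\otimes(\det R'')^{-n}\otimes\Sigma^\lambda(V_2/R')^*\otimes\det(V_2/R')^{n},\\
\omega\otimes\chi&=(\det R'')^{n}\otimes\det(V_2/R')^{-n}.
\end{aligned}
\]
It follows that
\[
\Pi_{D-j}(M)\otimes\chi\simeq H^j\bigl(Z,\Sigma^\lambda(V_2/R')^*\otimes\Sigma^\mu R''\bigr)
\]
as equivariant modules over $\CC[\uu]$. The projection $Z\to\uu$ is proper and $K$-equivariant. Over the open orbit it is a homogeneous fiber bundle, so cohomology commutes with passing to the fiber at $z=1$. That fiber is $\Fl(a,n-b)$, and the bundle restricts to $\Ec_{\lambda\mu}$ on it.\qed

\para{B. Proof of Proposition \ref{prop:bound}.}
By Lepowsky's theorem \cite{Le}, the trivial $\mathfrak{gl}(a+b)$-module has a finite resolution by generalized Verma modules for the blocks $b,a$. They are indexed by the $b$-element subsets $I\subset J$, and the one indexed by $I$ has positions $(I|\bar I)$ and homological degree $\inv(I)$. Parabolic induction is exact, so we obtain a resolution
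\[
0\to C_{ab}\to\dots\to C_0\to M\to0,\qquad C_p=\bigoplus_{\inv(I)=p}M(Y|I|\bar I|X).
\]
It gives a spectral sequence $E^1_{p,i}=\Pi_i(C_p)\Rightarrow\Pi_{p+i}(M)$ in $\Oc_K$. By Corollary \ref{cor:four}, its first page is the sum of the $\Delta(\eta_I)$ over admissible $I$. The total degree of $\Delta(\eta_I)$ is
\[
\inv(I)+\#\{(y,l)\in Y\times I:y<l\}+\#\{(k,x)\in\bar I\times X:k<x\}=D-j(I),
\]
because $|Y\times I|+|\bar I\times X|=D$. By Theorem \ref{thm:mult}, the multiplicity of $L(\nu)$ in total degree $D-j$ of the first page is $c_j(\nu)$. Both claims follow.\qed

\para{C. Proof of Proposition \ref{prop:vanish}.}
We argue for all $X,Y$ of the given sizes at once. Suppose that $L(\nu)$ is a composition factor of $\Pi_i(M)$ and that $\nu$ has a cup with ends $u<v$ in $J$. We derive a contradiction by induction on $v-u$. Passing to a cup nested inside the given one if necessary, we may assume that no label $\vee$ or $\wedge$ lies strictly between $u$ and $v$.

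The modules $L(\nu)$ and $M$ have the same central character, so the multiset of positions of $\nu$ is the union of $Y$, $J$ and $X$. The position $u$ occurs in it once and lies in $J$. Hence $u\notin X\cup Y$.

Suppose that $v=u+1$. Then $J$ is the only block containing $u$, and it also contains $u+1$. So $\theta_u^+M=0$, and by \eqref{eq:commute} we get $\theta_u^+\Pi_i(M)=0$. Since $\theta^+_u$ is exact, $\theta_u^+L(\nu)=0$. This contradicts Lemma \ref{lem:transl}(a).

Suppose that $v>u+1$. The label of $\nu$ at $u+1$ is not $\circ$, because $u+1\in J$. So it is $\times$, and $u+1$ lies in exactly one of the sets $X,Y$. Let $X',Y'$ be obtained by replacing $u+1$ with $u$ in that set. No such replacement is possible in $J$, which contains $u$. Hence
\[
\theta_u^-M=M(Y'|J|X').
\]
By \eqref{eq:commute} and Lemma \ref{lem:transl}(b), the module $\Pi_i\,M(Y'|J|X')$ has the composition factor $L(\nu')$. The diagram $\nu'$ has a cup with ends $u+1$ and $v$, both in $J$. This contradicts the inductive hypothesis.\qed

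\end{document}
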